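\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\sv}[1]{\|#1\|}
\newcommand{\ifsv}[1]{\|#1\|_{\mathrm{fol}}}
\newcommand{\stisv}[1]{\|#1\|_{\Z}^{\infty}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\id}{id}

\title[Simplicial volume and homology growth]{Simplicial volume does not linearly bound the homology growth of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

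\begin{document}

\begin{abstract}
We construct, in every even dimension $n\geq 10$, closed aspherical manifolds with residually finite fundamental group whose simplicial volume is arbitrarily small compared with their Euler characteristic. Thus the linear form of Gromov's question on these two invariants has a negative answer, even for residually finite groups.

It follows that, in a fixed dimension, no multiple of the simplicial volume bounds the growth of Betti numbers in residual towers of aspherical manifolds. The same holds for the integral foliated simplicial volume and, in odd dimensions at least~$13$, for the $L^2$-torsion.

The proof combines randomly labelled graphs, group theoretic Dehn filling and the reflection group trick.
\end{abstract}
\maketitle

\section{Introduction}

The simplicial volume $\sv M$ of an oriented closed connected manifold $M$ is the infimum of the $\ell^1$-norms of its real singular fundamental cycles~\cite{vbc}. For hyperbolic manifolds of a given even dimension it is proportional to the Euler characteristic. Gromov asked whether part of this relation survives for all aspherical manifolds~\cite[p.~232]{asymptotic}:

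\begin{quest}\label{q:vanishing}
Do the Euler characteristic and the $L^2$-Betti numbers of a closed aspherical manifold vanish whenever its simplicial volume does?
\end{quest}

The natural way to prove such an implication is by an inequality. All the invariants involved are multiplicative under finite coverings, which suggests the following form of the problem.

\begin{quest}\label{q:linear}
Given $n$, is there a constant $c_n$ such that $|\chi(M)|\leq c_n\cdot\sv M$ for all oriented closed connected aspherical $n$-manifolds~$M$? Is there one at least for manifolds with residually finite fundamental group?
\end{quest}

Such inequalities hold for hyperbolic manifolds and, by work of Sullivan and Smillie, for affine manifolds; see~\cite{BFR,LMR} for accounts of what is known. They also hold if real cycles are replaced by integral ones. The \emph{stable integral simplicial volume} $\stisv M$ is the infimum of $|c|_1/d$ over all integral fundamental cycles $c$ of all $d$-sheeted coverings of~$M$. The \emph{integral foliated simplicial volume} $\ifsv M$ uses fundamental cycles whose coefficients are integer valued functions on probability spaces with a measure preserving $\pi_1(M)$-action~\cite[p.~305f]{metric}. By results of Schmidt~\cite[Corollary~5.28]{schmidt} and of L\"oh and Pagliantini~\cite{LP},
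\begin{equation}\label{eq:sandwich}
|\chi(M)|\leq\sum_k b_k^{(2)}(M)\leq 2^{n+1}\ifsv M
\quad\text{and}\quad
\sv M\leq\ifsv M\leq\stisv M .
\end{equation}
This reduces both questions to a comparison of real and integral volumes. Frigerio, L\"oh, Pagliantini and Sauer~\cite{FLPS} proved that the three volumes agree for hyperbolic $3$-manifolds and for aspherical manifolds with residually finite amenable fundamental group, and that $\sv M<\ifsv M$ for hyperbolic manifolds of dimension at least~$4$. Their results leave room for a comparison up to a dimensional constant, which would suffice for both questions.

We show that there is no such comparison and that both parts of Question~\ref{q:linear} have a negative answer. We do not settle Question~\ref{q:vanishing}: the simplicial volume of our examples is small only relative to their Euler characteristic.

\subsection{Simplicial volume and the Euler characteristic}

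All manifolds in this article are piecewise linear. Our main result is the following.

\begin{thm}\label{thm:main}
Let $n\geq 10$ be even and let $\varepsilon>0$. There is an oriented closed connected aspherical $n$-manifold $M$ with residually finite fundamental group such that
\[
\chi(M)\neq0\qquad\text{and}\qquad \sv M\leq\varepsilon\cdot|\chi(M)|.
\]
\end{thm}

The examples come from a general way of closing up a manifold with boundary. It retains the Euler characteristic of the interior, while the simplicial volume depends only on the size of the boundary.

\begin{thm}[closing up]\label{thm:closing}
For every $n\geq9$ there is a constant $a_n$ with the following property. Let $C$ be an oriented compact connected aspherical $n$-manifold with residually finite fundamental group. Suppose that $\partial C$ is non-empty and connected, that $\pi_1(\partial C)\to\pi_1(C)$ is surjective, and that $\partial C$ has a triangulation with $t$ simplices. Then there are an oriented closed connected aspherical $n$-manifold $M$ with residually finite fundamental group and an integer $d\geq1$ such that
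\[
\sv M\leq a_n\cdot d\cdot t
\qquad\text{and}\qquad
\bigl|\chi(M)-d\cdot\chi(C)\bigr|\leq a_n\cdot d\cdot t .
\]
\end{thm}

To obtain Theorem~\ref{thm:main}, we take for $C$ a product of surfaces of large genus, each with one boundary component.

\subsection{Integral approximation and homology growth}

A \emph{residual chain} in a group $\Gamma$ is a descending sequence $(\Gamma_i)_i$ of finite index normal subgroups with trivial intersection. For $\Gamma=\pi_1(M)$ we write $M_i$ for the associated coverings. Homology growth along such a chain is bounded by the parametrized simplicial volume of the corresponding profinite action~\cite[Theorem~1.6]{FLPS}. The classical simplicial volume cannot take its place, whatever the constant.

\begin{cor}\label{cor:growth}
Let $n\geq10$ be even and let $c>0$. There is an oriented closed connected aspherical $n$-manifold $M$ with residually finite fundamental group~$\Gamma$ such that:
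\begin{enumerate}
\item $\stisv M\geq\ifsv M>c\cdot\sv M$;
\item there is a degree $k$ such that, for every field $\mathbb F$ and every residual chain,
\[
\liminf_{i\to\infty}\frac{\dim_{\mathbb F}H_k(M_i;\mathbb F)}{[\Gamma:\Gamma_i]}\geq b_k^{(2)}(M)>c\cdot\sv M .
\]
\end{enumerate}
\end{cor}

In odd dimensions, the $L^2$-torsion $\rho^{(2)}$ is the counterpart of the Euler characteristic; its conjectural relation to simplicial volume is discussed by L\"uck~\cite[Chapter~14]{lueck}.

\begin{cor}\label{cor:torsion}
Let $n\geq13$ be odd and let $c>0$. There is an oriented closed connected aspherical $\det$-$L^2$-acyclic $n$-manifold $M$ with residually finite fundamental group and $|\rho^{(2)}(\widetilde M)|>c\cdot\sv M$.
\end{cor}

\subsection{Method and related work}

The proof has a group theoretic and a geometric part.

First, we attach a $2$-complex to a finite covering of $C$ so that the boundary cycle acquires a small real filling (Theorem~\ref{thm:cheap}). The $2$-complex comes from a graph of large girth with randomly labelled edges, as in Gromov's random groups~\cite{random}. On average, the labels along a short directed path remember only its length. Hence bounded cocycles of the enlarged group become almost trivial on a free monoid mapping onto $\pi_1(C)$. We return from the monoid to $\pi_1(C)$ by splitting the inflation map in bounded cohomology. For epimorphisms of groups this splitting is a recent result~\cite{splitting}; we include a proof for monoids. Asphericity and residual finiteness come from the Dehn filling theorems of Osin, Groves and Manning, Sun, and Wise.

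Second, we thicken the $2$-complex and apply Davis' reflection group trick. The $2$-complex is far larger than $C$, so the reflections along its thickening must not contribute any simplicial volume. Reflections do contribute in general; see Milizia~\cite{milizia} for positivity results. We avoid this with a triangulation that has many infinite dihedral symmetries (Section~\ref{sec:product}), and we use these as amenable subgroups are used in Gromov's vanishing theorem~\cite{vbc}.

\subsection*{Organization of this article}
Section~\ref{sec:prelim} contains preliminaries on chains and means. Section~\ref{sec:cheap} constructs the small fillings. Section~\ref{sec:reflection} estimates the simplicial volume produced by the reflection group trick, and Section~\ref{sec:product} introduces the triangulations to which we apply it. The results above are proved in Section~\ref{sec:proofs}.

\section{Straight chains and means}\label{sec:prelim}

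\subsection{Straight chains}\label{subsec:straight}

All chains and cochains have real coefficients. We write $|\cdot|_1$ for the $\ell^1$-norm and $\|\cdot\|_\infty$ for its dual.

A \emph{straight $k$-simplex} in a CW-complex $Y$ is a sequence of $k$ composable homotopy classes of paths (a point if $k=0$). With the bar differential, these simplices span a chain complex $S_*(Y)$ that is functorial in $Y$. We use the following standard facts.
\begin{itemize}
\item If $Y$ is connected with fundamental group $\pi$, then $S_*(Y)=\R[\widetilde Y^{*+1}]_\pi$. The simplices with all vertices at a base point form the bar complex of $\pi$. For every non-empty free $\pi$-set $\mathcal Y$, the complex $\R[\mathcal Y^{*+1}]_\pi$ computes $H_*(\pi;\R)$.
\item Homotopic maps of spaces, and any two equivariant maps between given $\pi$-sets, induce chain homotopic maps. The prism operator is a chain homotopy of norm at most $k+1$ in degree $k$.
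\item For a finite covering $Y'\to Y$, summation over all lifts is a chain map $\tr\colon S_*(Y)\to S_*(Y')$.
\item Let $K$ be a simplicial complex with oriented chain complex $C_*(K)$, and let $f\colon K\to Y$ be continuous. Barycentric subdivision followed by $f$ gives a chain map $f_\#\colon C_*(K)\to S_*(Y)$. It has norm at most $(k+1)!$ in degree $k$ and is compatible with $\tr$.
\end{itemize}
For a boundary $z\in S_{n-1}(Y)$ we put
\[
\Fill_Y(z):=\inf\{|w|_1\mid w\in S_n(Y),\ \partial w=z\}.
\]
By the Hahn--Banach theorem, for every $w\in S_n(Y)$ there is a cocycle $c$ on $S_n(Y)$ with
\begin{equation}\label{eq:HB}
\|c\|_\infty\leq1\qquad\text{and}\qquad c(w)=\inf_y|w+\partial y|_1\geq\Fill_Y(\partial w).
\end{equation}

\subsection{Surjections from monoids}

For a monoid $P$, let $C_b^k(P)$ be the space of bounded functions on $P^k$, with the bar coboundary. When $P$ is a group, the splitting in the next lemma was obtained in~\cite{splitting}.

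\begin{lemma}\label{lem:split}
Let $p\colon P\to Q$ be a surjective homomorphism from a monoid to a group. Then there is a cochain map $\Psi\colon C_b^*(P)\to C_b^*(Q)$ of norm at most~$1$ with $\Psi\circ p^*=\id$.
\end{lemma}

\begin{proof}
For $g\in Q$, let $\mathcal M_g$ be the set of means on $P$ that are concentrated on $p^{-1}(g)$. It is non-empty, convex and weak$^*$ compact. The convolution
\[
(\mu\nu)(\varphi):=\int\Bigl(\int\varphi(xy)\,d\nu(y)\Bigr)d\mu(x)
\]
is associative, it is affine and continuous in $\mu$, and $\mathcal M_g\mathcal M_h\subset\mathcal M_{gh}$.

By compactness, the semigroup $\mathcal M_1$ has a minimal non-empty closed left ideal $\mathcal I$. Then $\mathcal I=\mathcal M_1\nu$ for all $\nu\in\mathcal I$, so $\mathcal I$ is convex. Given $\nu\in\mathcal I$, the Markov--Kakutani theorem provides $\mu\in\mathcal I$ with $\mu\nu=\mu$. Since $\mathcal I=\mathcal M_1\mu$, right multiplication by $\nu$ is the identity on $\mathcal I$. Fix $e\in\mathcal I$. It follows that $ee=e$ and $e\nu e=e$ for all $\nu\in\mathcal M_1$.

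Let $\mu,\mu'\in\mathcal M_g$ and choose $\nu\in\mathcal M_{g^{-1}}$. Then
\[
e\mu e=e\mu\cdot e(\nu e\mu')e=e(\mu e\nu)e\cdot\mu'e=e\mu'e .
\]
Thus $\mu_g:=e\mu e\in\mathcal M_g$ depends only on $g$, and therefore $\mu_g\mu_h=\mu_{gh}$. Define
\[
(\Psi c)(g_1,\dots,g_k):=\int\cdots\int c(x_1,\dots,x_k)\,d\mu_{g_k}(x_k)\cdots d\mu_{g_1}(x_1).
\]
The identity $\mu_g\mu_h=\mu_{gh}$ shows that $\Psi$ commutes with each term of the coboundary. The other two properties are clear.
\end{proof}

\section{Small fillings in residually finite groups}\label{sec:cheap}

In this section we prove the following.

\begin{thm}[small fillings]\label{thm:cheap}
Let $C$ be a finite connected aspherical complex with residually finite fundamental group, and let $\Theta\subset C$ be a finite connected graph with $\pi_1(\Theta)\to\pi_1(C)$ surjective. Let $n\geq2$ and let $\zeta\in S_{n-1}(C)$ be a boundary. Then there are a covering $C'\to C$ of finite degree $D\geq 1$, possibly disconnected, and a finite $2$-complex $Z$ containing the preimage $\Theta'$ of $\Theta$, such that $B:=C'\cup_{\Theta'}Z$ has the following properties:
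\begin{enumerate}
\item $B$ is connected and aspherical, and $\pi_1(B)$ is residually finite;
\item $\Fill_B(\tr\zeta)\leq(2n+2)\cdot D\cdot|\zeta|_1$.
\end{enumerate}
\end{thm}

The point is that the bound does not involve $\Fill_C(\zeta)$.

\subsection{Setup}

Fix a vertex $o\in\Theta$ and put $Q:=\pi_1(C,o)$. Choose a rose $\Omega$ with $k\geq2$ oriented petals and a based map $\Omega\to\Theta$ such that the petals generate $Q$ as a monoid. Let $P$ be the free monoid on the petals and let $p\colon P\to Q$ be the resulting surjection. We regard $w\in P$ as an edge path in $\Omega$, of length $|w|$.

\subsection{Randomly labelled graphs}

Let $X\to\Omega$ be a finite covering and let $X\to R$ be a map of graphs sending edges to edges. For $w\in P$, lift $w$ to $X$ at a uniformly chosen vertex and map the lift to $R$. We denote the distribution of the resulting edge path by $\nu_w$.

\begin{lemma}\label{lem:labels}
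For every $L\geq1$ there are a finite connected covering $X\to\Omega$ and an immersion $X\to R$ into a finite rose such that:
\begin{enumerate}
\item $\pi_1(X)$ is malnormal in $\pi_1(R)$;
\item $|\nu_w-\nu_{w'}|_1\leq1/L$ for all $w,w'\in P$ with $|w|=|w'|\leq L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Margulis' graphs~\cite{margulis}. Embed $\pi_1(\Omega)$ in $\mathrm{SL}_2(\Z)$ and let $X$ be the covering given by reduction modulo a large prime $\ell$. Its vertex set $V$ has at most $\ell^3$ elements. A non-identity matrix that is trivial modulo $\ell$ has norm at least $\ell-1$, so the girth of $X$ is at least a fixed positive multiple of $\log\ell$. Writing $h+1$ for the girth, we obtain $|V|\leq a^h$ for a constant $a$ independent of $\ell$. Fix an integer $q\geq 2k$ with $q^{1/3}>(2ka)^2$.

Independently at each vertex, colour the $2k$ incident half-edges by a uniformly chosen injection into $\{1,\dots,q\}$. Label each oriented edge by the pair consisting of the colours of its initial and terminal halves. This defines an immersion into the rose $R$ with $q^2$ petals. We show that (1) and~(2) hold with probability tending to $1$ as $\ell\to\infty$.

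If (1) fails, then a non-diagonal component of $X\times_RX$ contains a cycle~\cite{stallings}. Hence $X$ contains two reduced paths of length $h$ with the same image in $R$, whose vertices satisfy $v_i\neq v_i'$ for all $i$. Fix two reduced paths with $v_i\neq v'_i$ for all $i$. If their images agree, then for each $i<h$ the half-edges through which they leave $v_i$ and $v_i'$ have the same colour. Each of these $h$ events has probability $1/q$. Both paths are embedded, so each pair $\{v_i,v_i'\}$ meets at most two of the others. We can therefore select at least $h/3$ disjoint pairs, and the corresponding events are independent. Thus (1) fails with probability at most
\[
|V|^2(2k)^{2h}q^{-h/3}\leq\bigl((2ka)^2q^{-1/3}\bigr)^h\longrightarrow0 .
\]

For (2), suppose that $h\geq L$. Every lift of a word $w$ with $|w|\leq L$ is then embedded and follows the orientation of the edges. Hence the probability that it has a given image $u$ depends only on $u$ and $|w|$. The lift at one vertex meets the lifts at boundedly many other vertices, so the random variable $\nu_w(u)$ has variance $O(1/|V|)$. The number of pairs $(w,u)$ to be considered does not depend on $\ell$, and Chebyshev's inequality gives~(2).
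\end{proof}

\subsection{Dehn fillings}

The next statement collects known results.

\begin{thm}\label{thm:dehn}
Let $H$ be a finitely generated malnormal subgroup of a finitely generated free group $F$. There is a finite index normal subgroup $H_0$ of $H$ such that the following holds for every normal subgroup $\Lambda$ of $H$ contained in $H_0$, with $G:=F/\ncl\Lambda$.
\begin{enumerate}
\item The map $H/\Lambda\to G$ is injective, and $G$ is hyperbolic relative to its image.
\item The group $\ncl\Lambda$ is the free product of the subgroups $g\Lambda g^{-1}$, where $g$ runs through a suitable set of representatives of $F/H\ncl\Lambda$.
\item If $H/\Lambda$ is residually finite, then so is $G$.
\end{enumerate}
\end{thm}

\begin{proof}
The subgroup $H$ is quasiconvex and malnormal, so $F$ is hyperbolic relative to $H$~\cite{bowditch}. Provided that $\Lambda$ avoids a certain finite subset of $H\setminus\{1\}$, part (1) is the Dehn filling theorem~\cite{osin,GM} and part (2) is the Cohen--Lyndon property~\cite{sun}. Wise's malnormal special quotient theorem~\cite{wise,AGM} provides a finite index subgroup of $H$ such that $G$ is virtually special, and hence residually finite, whenever $\Lambda$ lies in this subgroup and $H/\Lambda$ is finite. As $H$ is residually finite, we can choose $H_0$ to meet all these requirements.

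Now let $H/\Lambda$ be residually finite and let $1\neq g\in G$. By the Dehn filling theorem for the pair $(G,H/\Lambda)$~\cite[Theorem~1.1]{osin}, the element $g$ survives in every filling whose kernel avoids a certain finite set of non-trivial elements of $H/\Lambda$. So $g$ survives in $F/\ncl{\Lambda'}$ for some finite index normal subgroup $\Lambda'$ of $H$ with $\Lambda\subset\Lambda'\subset H_0$. This group is residually finite, which proves~(3).
\end{proof}

\subsection{The enlarged complex}\label{subsec:B}

Fix $L$ and take $X\to\Omega$ and $X\to R$ from Lemma~\ref{lem:labels}. Put $F:=\pi_1(R)$ and $H:=\pi_1(X)$. The composition $X\to\Omega\to C$ induces a homomorphism $\rho\colon H\to Q$ whose image has finite index. With $H_0$ as in Theorem~\ref{thm:dehn}, let
\[
\Lambda:=H_0\cap\ker\rho,\qquad G:=F/\ncl\Lambda .
\]
The group $H/\Lambda$ embeds in $H/H_0\times Q$. So $H/\Lambda$ and $G$ are residually finite. Choose a finite index normal subgroup $\pi$ of $G$ that meets the finite subgroup $(\ker\rho)/\Lambda$ trivially. Let $F'\subset F$ be its preimage and put $H':=H\cap F'$. Then $H'\cap\ker\rho=\Lambda$.

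Let $R'\to R$ be the covering associated with $F'$, and let $X':=X\times_RR'$. Every component $X_j$ of $X'$ is a copy of the covering of $X$ associated with $H'$. For each $j$, take a copy $C_j$ of the covering of $C$ associated with $\rho(H')$, and put $C':=\bigsqcup_jC_j$. The map $X_j\to C$ lifts to $C_j$, and on fundamental groups this lift is the projection $H'\to H'/\Lambda$. We obtain maps
\[
\Theta'\xleftarrow{\ \beta\ }X'\xrightarrow{\ \alpha\ }R' .
\]
Let $Z$ be their double mapping cylinder and let $B:=C'\cup_{\Theta'}Z$.

\begin{lemma}\label{lem:B}
The complex $B$ is connected and aspherical, and $\pi_1(B)\cong\pi$.
\end{lemma}

\begin{proof}
The components $X_j$ correspond to the double cosets $F'\backslash F/H$. By van Kampen's theorem, $\pi_1(B)$ is the quotient of $F'$ by the normal closure of the subgroups $g\Lambda g^{-1}$, with one $g$ from each double coset. This quotient is $F'/\ncl\Lambda=\pi$.

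The preimage of $R'$ in $\widetilde B$ is a connected graph with fundamental group $\ncl\Lambda$. The components of the preimage of $X'$ are indexed by $F/H\ncl\Lambda$, and their fundamental groups map isomorphically to the corresponding conjugates of $\Lambda$. Since $\pi_1(X_j)\to\pi_1(C_j)$ is onto, they correspond bijectively to the components of the preimage of $C'$. The latter are contractible, because $H'/\Lambda$ injects into $\pi$. The Mayer--Vietoris sequence now shows that the reduced integral homology of $\widetilde B$ consists of the kernel and the cokernel of
\[
\bigoplus_{g\in F/H\ncl\Lambda}H_1(g\Lambda g^{-1};\Z)\longrightarrow H_1(\ncl\Lambda;\Z).
\]
This map is an isomorphism by Theorem~\ref{thm:dehn}(2). So $\widetilde B$ is contractible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cheap}}

Write $B_L$ for the complex just constructed and $D_L$ for the degree of $C'\to C$. Property (1) holds for every $L$. We show that property (2) holds for some $L$.

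Move all vertices of $\zeta$ to $o$ along chosen paths. This gives a cycle $\zeta_0$ in the bar complex of $Q$ with
\[
|\zeta_0|_1\leq|\zeta|_1\qquad\text{and}\qquad\Fill_C(\zeta-\zeta_0)\leq n|\zeta|_1 .
\]
Choose a bar chain $\omega$ with $\partial\omega=\zeta_0$. We may assume that $\zeta\neq0$, and it suffices to find $L$ with $\Fill_{B_L}(\tr\zeta_0)\leq(n+2)D_L|\zeta|_1$.

By~\eqref{eq:HB}, there are cocycles $c_L$ on $S_n(B_L)$ with $\|c_L\|_\infty\leq1$ and $c_L(\tr\omega)\geq\Fill_{B_L}(\tr\zeta_0)$. Put
\[
b_L:=D_L^{-1}\cdot c_L\circ\tr\ \in C_b^n(Q).
\]
Let $\operatorname{av}$ be the chain map from the bar complex of $P$ to $S_*(X')$ that averages over all lifts, and put
\[
e_L:=c_L\circ\alpha_*\circ\operatorname{av}\ \in C_b^n(P).
\]
Both $b_L$ and $e_L$ are cocycles of norm at most $1$.

The map from the vertices of $X_j$ to the fibre of $C_j$ over $o$ is an equivariant map of transitive $\pi_1(\Omega)$-sets. So all its fibres have the same size, and this size does not depend on $j$. Hence $c_L\circ\beta_*\circ\operatorname{av}=p^*b_L$. As $\alpha$ and $\beta$ are homotopic in $B_L$, we obtain
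\[
p^*b_L=e_L+\delta h_L\qquad\text{with}\qquad\|h_L\|_\infty\leq n .
\]

A vertex of $X'$ is a pair consisting of a vertex of $X$ and a vertex of $R'$. Moreover, a path in $R'$ is determined by its initial vertex and its image in $R$. Thus Lemma~\ref{lem:labels}(2) yields
\[
\bigl|e_L(w_1,\dots,w_n)-e_L(w_1',\dots,w_n')\bigr|\leq1/L
\]
whenever $|w_i|=|w_i'|$ for all $i$ and $\sum_i|w_i|\leq L$.

Pass to a subsequence along which $b_L$, $e_L$ and $h_L$ converge pointwise to $b$, $e$ and $h$. Then $p^*b=e+\delta h$, and $e$ depends only on the lengths of its arguments. So $e$ is the pullback of a cocycle of norm at most $1$ on the monoid $(\N,+)$. Applying an invariant mean on $\N$ to the first variable gives $e=\delta h'$ with $\|h'\|_\infty\leq1$. By Lemma~\ref{lem:split},
\[
b=\Psi p^*b=\delta\Psi(h+h'),
\]
and therefore $b(\omega)=\Psi(h+h')(\zeta_0)\leq(n+1)|\zeta|_1$. The chain $\omega$ has finite support and does not depend on $L$. For large $L$ in the subsequence we conclude that
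\[
D_L^{-1}\Fill_{B_L}(\tr\zeta_0)\leq b_L(\omega)\leq(n+2)|\zeta|_1 .
\]
This proves Theorem~\ref{thm:cheap}.\qed

\section{Simplicial volume and the reflection group trick}\label{sec:reflection}

\subsection{Setup}

We recall Davis' construction~\cite[Chapter~11]{davis}. Let $N$ be an oriented compact connected aspherical $n$-manifold with non-empty boundary and fundamental group $\pi$. Let $K$ be a flag triangulation of $\partial N$ with vertex set $I$. The \emph{mirror} of $v\in I$ is the closed star of $v$ in the barycentric subdivision of $K$. Put
\[
M(N,K):=\bigl((\Z/2)^I\times N\bigr)/\!\sim\,,
\]
where $(g,x)\sim(gv,x)$ if $x$ lies in the mirror of $v$. This is an orientable closed connected aspherical $n$-manifold.

Let $\widetilde K$ be the preimage of $K$ in $\widetilde N$, and let $W$ be the right-angled Coxeter group of $\widetilde K$. The universal covering of $M(N,K)$ is obtained from $W\times\widetilde N$ by the same rule. The group $\Gamma:=W\rtimes\pi$ acts on it, and the group of deck transformations is the kernel $\Gamma_0$ of the natural map $\Gamma\to(\Z/2)^I$. Counting cells gives
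\begin{equation}\label{eq:euler}
\chi\bigl(M(N,K)\bigr)=2^{|I|}\Bigl(\chi(N)+\sum_{\tau\in K}\bigl(-\tfrac12\bigr)^{|\tau|}\Bigr).
\end{equation}
Here and below, simplices are non-empty sets of vertices, and $|\tau|$ is the number of vertices of $\tau$.

\begin{lemma}\label{lem:rf}
If $\pi$ is residually finite, then so is $\Gamma$.
\end{lemma}

\begin{proof}
It suffices to separate an element $1\neq w\in W$ from the identity. It lies in the subgroup generated by a finite set $J$ of vertices. For a suitable finite index normal subgroup $\pi'$ of $\pi$, the graph spanned by $J$ embeds as an induced subgraph in the finite complex $\widetilde K/\pi'$. Then $w$ survives in the Coxeter group $W'$ of this complex. The quotient $W'\rtimes\pi/\pi'$ of $\Gamma$ is residually finite, because $W'$ is finitely generated and linear.
\end{proof}

\subsection{An upper bound for the simplicial volume}

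\begin{defn}
An \emph{amenable extension} of $K$ is a simplicial complex $K^+\supset K$ with the same vertices, together with a map $f\colon K^+\to N$ extending the inclusion of $K$, such that the following holds. In every simplex of $K^+$, each vertex is non-adjacent in $K$ to at most one other vertex of that simplex.
\end{defn}

\begin{prop}\label{prop:volume}
Let $(K^+,f)$ be an amenable extension of $K$, and let $z\in C_{n-1}(K^+)$ be a cycle that is homologous in $K^+$ to the fundamental cycle $[K]$. Then
\[
\sv{M(N,K)}\leq2^{|I|}\bigl(\Fill_N(f_\#z)+n\cdot n!\cdot|z|_1\bigr).
\]
\end{prop}

\begin{proof}
Let $\widetilde K^+$ be the covering of $K^+$ induced by $f$ from $\widetilde N\to N$. Let $\mathcal Y$ be the disjoint union of the set $\widetilde N$ and the set of simplices of $\widetilde K^+$. This is a free $\pi$-set. For $y\in\widetilde N$ put $W_y:=1$, and for a simplex $y$ let $W_y\subset W$ be generated by its vertices. Each $W_y$ is a finite product of groups of order two and infinite dihedral groups, and so it is amenable. The group $\Gamma$ acts on
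\[
\mathcal X:=\{(y,wW_y)\mid y\in\mathcal Y,\ w\in W\}
\]
as follows: $W$ acts by left multiplication on the second entry, and $g\in\pi$ sends $(y,wW_y)$ to $(gy,gwg^{-1}W_{gy})$. We identify $y\in\mathcal Y$ with $(y,W_y)$. Its stabilizer is $W_y$.

As all stabilizers are amenable, the $\Gamma_0$-invariant bounded functions on $\mathcal X^{*+1}$ compute $H_b^*(\Gamma_0;\R)$ isometrically~\cite[Chapter~4]{frigerio}. By duality, $\sv{M(N,K)}$ is the supremum of the values of such $n$-cocycles of norm at most $1$ on the fundamental class. These values can be computed using any equivariant map from the vertices of a lifted triangulation to $\mathcal X$.

Extend the barycentric subdivision of $K$ to a triangulation of $N$, and order its vertices so that barycentres appear by increasing dimension. In $\widetilde N$, send each interior vertex to itself and the barycentre of $\tau\in\widetilde K$ to $\tau\in\mathcal Y$. This extends to a $\Gamma$-equivariant map on the vertices of the universal covering of $M(N,K)$. Let $[N]\in\R[\mathcal Y^{n+1}]_\pi$ be the image of the relative fundamental cycle. Barycentric subdivision defines a chain map $\sd\colon C_*(K^+)\to\R[\mathcal Y^{*+1}]_\pi$, and $\partial[N]=\sd[K]$.

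Let $c$ be a $\Gamma_0$-invariant cocycle on $\mathcal X^{n+1}$ with $\|c\|_\infty\leq1$. Let $\eta\colon\Gamma\to\{\pm1\}$ be the orientation character and put
\[
\bar c:=2^{-|I|}\sum_{\gamma\in\Gamma/\Gamma_0}\eta(\gamma)\cdot c\circ\gamma .
\]
The value of $c$ on the fundamental class is $2^{|I|}\bar c([N])$. We have $\bar c\circ\gamma=\eta(\gamma)\bar c$. So $\bar c$ is $\pi$-invariant, and it vanishes on every tuple that is fixed by a reflection. A flag of simplices of $\widetilde K^+$ is fixed by the reflection in any vertex of its smallest member. Hence $\bar c\circ\sd=0$.

Write $z=[K]+\partial x$. The $\pi$-map $\mathcal Y\to\widetilde N$ that fixes $\widetilde N$ and sends each simplex to the image of its barycentre takes $\sd z$ to $f_\#z$. The prism operator therefore gives a chain $u$ with
\[
\partial u=\sd z-f_\#z\qquad\text{and}\qquad|u|_1\leq n\cdot n!\cdot|z|_1 .
\]
If $w\in S_n(N)$ is any filling of $f_\#z$, then $[N]+\sd x-u-w$ is a cycle in $\R[\mathcal Y^{n+1}]_\pi$. It is a boundary, because $H_n(\pi;\R)=H_n(N;\R)=0$. Thus $\bar c([N])=\bar c(u+w)\leq|u|_1+|w|_1$, and the claim follows.
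\end{proof}

\section{Triangulations of products with a disc}\label{sec:product}

\subsection{Setup}

Let $Y$ be a finite simplicial complex, let $Y_0$ be a subcomplex, and let $r>\dim Y$. We also regard $Y$ and $Y_0$ as the posets of their simplices. Let $O$ be the poset with elements $(i,\pm)$ for $1\leq i\leq r$, where $(i,\epsilon)<(j,\epsilon')$ if and only if $i<j$. Let $O^*$ be obtained by adding a largest element $*$. We call $i$ the \emph{level} of $(i,\epsilon)$ and give $*$ the level $r+1$. Sending $(i,\pm)$ to $\pm e_i$ and $*$ to $0$ identifies the order complex of $O^*$ with the cross-polytope $D^r\subset\R^r$.

Let $T(Y,Y_0)$ be the order complex of the subposet
\[
(Y\times O)\cup(Y_0\times O^*)
\]
of the product poset $Y\times O^*$. It is a flag triangulation of
\[
(Y\times\partial D^r)\cup(Y_0\times D^r).
\]

We call the vertices $(\sigma,i,+)$ and $(\sigma,i,-)$ \emph{twins}. A vertex of a simplex $\tau$ is \emph{lonely} if its level is at most $r$ and no other vertex of $\tau$ has this level. Let $T^+(Y,Y_0)$ be the complex whose simplices arise from those of $T(Y,Y_0)$ by adding the twins of some of the lonely vertices. Comparability of vertices of different levels does not depend on the signs. Hence, within a simplex of $T^+(Y,Y_0)$, only twins are non-adjacent in $T(Y,Y_0)$. Every such simplex projects to a chain in the poset $Y$, so affine extension defines a map
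\[
f\colon T^+(Y,Y_0)\longrightarrow Y\times D^r .
\]
These constructions are compatible with subcomplexes and with coverings.

\subsection{Anti-invariant chains}

For $1\leq i\leq r$, the \emph{$i$-th flip} exchanges all twins of level $i$. It corresponds to the reflection of $D^r$ in the $i$-th coordinate. Let $A_*(Y,Y_0)\subset C_*(T^+(Y,Y_0))$ be the subcomplex of chains on which every flip acts by $-1$.

\begin{lemma}\label{lem:acyclic}
There is a constant $\kappa_r$, depending only on $r$, such that every cycle $x\in A_*(Y,Y_0)$ is the boundary of a chain $u\in A_*(Y,Y_0)$ with $|u|_1\leq\kappa_r|x|_1$.
\end{lemma}

\begin{proof}
We first show that $A_*(Y,Y_0)$ has trivial homology. The \emph{shadow} of a simplex is the chain in $Y\times\{1,\dots,r+1\}$ obtained by forgetting the signs. Filter $C_*(T^+(Y,Y_0))$ by the cardinality of the shadow. The associated graded complex is a direct sum over shadows. Up to a shift, each summand is a tensor product of $r$ complexes, and the $i$-th flip acts on the $i$-th factor. This factor is
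\begin{itemize}
\item $\R$ with the trivial action, if the shadow has no element of level $i$;
\item the chain complex of an edge with its reflection, if the shadow has exactly one element of level $i$;
\item the chain complex of two points, otherwise.
\end{itemize}
In the first two cases, the anti-invariant part of the factor has trivial homology. If the third case occurred for every $i$, then the shadow would project to a chain with at least $r+1$ elements in the poset $Y$. This is impossible, as $\dim Y<r$. So $A_*(Y,Y_0)$ has trivial homology.

The complex $A_*(Y,Y_0)$ has a basis of signed orbit sums of simplices, and these have disjoint supports. Each basis element $x$ lies in $A_*(\sigma,\sigma\cap Y_0)$ for a smallest closed simplex $\sigma$ of $Y$, and this subcomplex also has trivial homology. By induction on the degree, choose $s(x)$ in this subcomplex with $\partial s(x)=x-s(\partial x)$. There are only finitely many isomorphism types of pairs $(\sigma,\sigma\cap Y_0)$. Hence the contraction $s$ can be chosen with norm bounded in terms of $r$.
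\end{proof}

\subsection{The contribution to the Euler characteristic}

\begin{lemma}\label{lem:euler}
We have $\sum_{\tau\in T(Y,Y_0)}(-\frac12)^{|\tau|}=-\chi(Y)$.
\end{lemma}

\begin{proof}
Give a simplex $\tau$ the weight $(-\frac12)^{|\tau|}$, and in this proof allow the empty simplex. For a chain $\gamma$ in the poset $Y$, let $e(\gamma)$ be the total weight of the simplices that project onto $\gamma$. It suffices to show that $e(\gamma)=(-1)^{|\gamma|}$. Since $e(\emptyset)=1$, this follows by M\"obius inversion once we know that $\sum_{\gamma'\subset\gamma}e(\gamma')=0$ for every non-empty chain $\gamma$.

Identify $\gamma$ with $\{1,\dots,m\}$, where $m\leq r$. Let $E_i(a)$ be the total weight of the simplices whose vertices have level at least $i$ and project into $\{a,\dots,m\}$. Sorting these simplices by their vertices of level $i$, we find for $i\leq r$ that
\[
E_i(a)=E_{i+1}(a)+\sum_{\emptyset\neq J\subset\{a,\dots,m\}}2\cdot\bigl(-\tfrac12\bigr)^{|J|}\cdot E_{i+1}(\max J).
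\]
The term for $J=\{a\}$ cancels $E_{i+1}(a)$. So $E_i(a)$ is a linear combination of the numbers $E_{i+1}(b)$ with $a<b\leq m$. Applying this $m$ times gives $E_1(1)=0$, as required.
\end{proof}

\section{Closing up aspherical manifolds}\label{sec:proofs}

We first prove Theorem~\ref{thm:closing}. Let $C$ and $t$ be as in the theorem, and put $r:=n-4\geq5$. The constants implied by $O(\cdot)$ depend only on $n$.

\begin{rem}\label{rem:collar}
Every triangulation $T$ of the boundary of a compact manifold extends to the whole manifold. Indeed, start with a triangulation of the manifold that restricts to a subdivision of $T$, and attach an external collar with $T$ at its outer end. Triangulate the prisms over the simplices of $T$ in order of increasing dimension, by coning their boundaries from interior points. This multiplies the number of simplices by at most a constant depending on the dimension.
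\end{rem}

\subsection{Preparing the boundary}

\begin{lemma}\label{lem:boundary}
There is a decomposition $\partial C=(U\times D^r)\cup V$ into two submanifolds with common boundary such that:
\begin{enumerate}
\item $U$ is a compact connected $3$-manifold, triangulated with $O(t)$ simplices, that deformation retracts onto a graph $\Theta$ with $\pi_1(\Theta)\to\pi_1(C)$ surjective;
\item $V$ has a flag triangulation $K_V$ with $O(t)$ simplices in which $\partial V$ is a full subcomplex equal to $T(U,\partial U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the standard $(n-1)$-simplex $\Delta$, join the barycentre to the barycentres of the $n$ facets. A regular neighbourhood of this tree is a ball that meets each facet in a ball in the interior of that facet. We may identify it with $E\times D^r$, where $E$ is a $3$-ball, so that it meets the $i$-th facet in $E_i\times D^r$ for disjoint discs $E_i\subset\partial E$. Triangulate $E$ so that each $E_i$ is a full subcomplex. Triangulate $\Delta$ so that $E\times D^r$ is a subcomplex which subdivides the order complex of $E\times O^*$. These choices depend only on $n$.

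The barycentric subdivision of $\partial C$ has $O(t)$ simplices. It admits a simplicial map to $\Delta$ that is an isomorphism on each top-dimensional simplex. The preimage of $E\times D^r$ is a product $U\times D^r$, where $U$ consists of copies of $E$ glued along the discs $E_i$. It is a regular neighbourhood of the dual graph, which is connected and carries $\pi_1(\partial C)$. This proves~(1).

Let $V$ be the closure of the complement. The triangulation pulled back from $\Delta$ has $O(t)$ simplices and subdivides $T(U,\partial U)$ on $\partial V$. By Remark~\ref{rem:collar}, $V$ has a triangulation with $O(t)$ simplices that restricts to $T(U,\partial U)$. Let $K_V$ be its barycentric subdivision relative to $\partial V$. A simplex of $K_V$ consists of a possibly empty simplex $\tau$ of $\partial V$ and the barycentres of a chain of simplices that contain $\tau$ and do not lie in $\partial V$. Hence $\partial V$ is full, and $K_V$ is flag because $T(U,\partial U)$ is.
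\end{proof}

Let $[K_V]$ be the fundamental chain of $V\subset\partial C$. Its boundary is, up to sign, the fundamental cycle of $\partial(U\times D^r)$. The flips reverse the orientation of this manifold, so $\partial[K_V]\in A_{n-2}(U,\partial U)$. By Lemma~\ref{lem:acyclic}, there is $u\in A_{n-1}(U,\partial U)$ such that
\[
z:=[K_V]+u
\]
is a cycle in $K_V\cup T^+(U,\partial U)$ with $|z|_1=O(t)$. The inclusion of $V$ and the map of Section~\ref{sec:product} combine to a map $f$ from this complex to $C$. Put
\[
\zeta:=f_\#z\in S_{n-1}(C).
\]
Then $|\zeta|_1=O(t)$. The hypotheses on $\partial C$ give $H_{n-1}(C;\R)\cong H^1(C,\partial C;\R)=0$, so $\zeta$ is a boundary.

\subsection{Thickening the $2$-complex}

Apply Theorem~\ref{thm:cheap} to $C$, $\Theta$ and $\zeta$. We obtain a covering $C'\to C$ of degree $D$ and a complex $B=C'\cup_{\Theta'}Z$. Let $U'$, $V'$ and $K_{V'}$ be the preimages of $U$, $V$ and $K_V$, and let $u'$ and $z'$ be the transfers of $u$ and $z$.

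Start with $U'\times[0,1]$ and attach one handle for each cell of $Z\setminus\Theta'$, on the side of $U'\times\{1\}$. We attach the $1$-handles compatibly with the orientation coming from $C'$. At that stage every loop is homotopic into the upper boundary, which is an orientable $3$-manifold. So the attaching maps of the $2$-cells can be represented by disjoint framed circles. The result is an oriented compact $4$-manifold $Y$ with $U'=U'\times\{0\}\subset\partial Y$ that is homotopy equivalent to $U'\cup_{\Theta'}Z$ relative to $U'$. Therefore
\[
N:=C'\cup_{U'\times D^r}(Y\times D^r)
\]
is an oriented compact $n$-manifold that is homotopy equivalent to $B$ relative to $C'$. In particular, $N$ is connected and aspherical, $\pi_1(N)$ is residually finite, and
\begin{equation}\label{eq:fill}
\Fill_N(\tr\zeta)=O(Dt).
\end{equation}

Let $Y_0$ be the closure of $\partial Y\setminus U'$. By Remark~\ref{rem:collar}, the triangulation of $U'$ extends over $Y_0$ and then over $Y$. We need no bound on the size of this extension. The complex
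\[
K:=K_{V'}\cup T(Y,Y_0)
\]
triangulates $\partial N$. It is flag, being the union of two flag complexes along the common full subcomplex $T(U',\partial U')$. Moreover, $K^+:=K_{V'}\cup T^+(Y,Y_0)$, with its natural map $f$ to $N$, is an amenable extension of $K$.

\subsection{Conclusion of the proof of Theorem~\ref{thm:closing}}

Put $M:=M(N,K)$ and $d:=2^{|I|}D$, where $I$ is the vertex set of $K$. By Lemma~\ref{lem:rf}, the group $\pi_1(M)$ is residually finite.

Write $[K]=[K_{V'}]+[T]$, where $[T]$ is the fundamental chain of $T(Y,Y_0)$. The flips reverse the orientation of $Y\times D^r$, so
\[
[K]-z'=[T]-u'
\]
is a cycle in $A_{n-1}(Y,Y_0)$. Since $\dim Y=4<r$, it is a boundary by Lemma~\ref{lem:acyclic}. Thus $z'$ is homologous to $[K]$ in $K^+$. We have $f_\#z'=\tr\zeta$ and $|z'|_1=O(Dt)$. Proposition~\ref{prop:volume} and~\eqref{eq:fill} now give
\[
\sv M=O(dt).
\]

For the Euler characteristic, note that
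\[
\chi(N)=D\cdot\chi(C)+\chi(Y)-D\cdot\chi(U)=D\cdot\chi(C)+\chi(Y)+O(Dt).
\]
Only $O(Dt)$ simplices of $K$ lie outside $T(Y,Y_0)$. So Lemma~\ref{lem:euler} gives
\[
\sum_{\tau\in K}\bigl(-\tfrac12\bigr)^{|\tau|}=-\chi(Y)+O(Dt).
\]
The two terms $\chi(Y)$ cancel in~\eqref{eq:euler}, and we obtain $\chi(M)=d\cdot\chi(C)+O(dt)$.\qed

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $n=2m$. Let $\Sigma_g$ be the oriented compact surface of genus $g\geq1$ with one boundary component, and put $C:=(\Sigma_g)^m$. This manifold is aspherical. Its fundamental group is a product of free groups and hence residually finite. As $m\geq2$, the boundary $\partial C$ is connected and contains a copy of each factor through a common base point. So $\pi_1(\partial C)\to\pi_1(C)$ is surjective.

The surface $\Sigma_g$ has a triangulation with $O(g)$ simplices and exactly three boundary edges. In the product cell structure, $\partial C$ then has $O(g^{m-1})$ cells, and barycentric subdivision gives a triangulation with $t=O(g^{m-1})$ simplices. On the other hand, $|\chi(C)|=(2g-1)^m$. For large $g$, the manifold $M$ of Theorem~\ref{thm:closing} therefore satisfies $\chi(M)\neq0$ and
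\[
\frac{\sv M}{|\chi(M)|}\leq\frac{a_n\cdot t}{(2g-1)^m-a_n\cdot t}=O(1/g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Take $M$ from Theorem~\ref{thm:main} with $\varepsilon<(2^{n+1}c)^{-1}$. Part (1) follows from~\eqref{eq:sandwich}. Moreover, for some $k$ we have
\[
b_k^{(2)}(M)\geq\frac{|\chi(M)|}{n+1}>c\cdot\sv M .
\]
Part (2) now follows from L\"uck's approximation theorem~\cite[Chapter~13]{lueck} and the universal coefficient theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
Fix an oriented closed connected hyperbolic $3$-manifold $M_0$. It is $\det$-$L^2$-acyclic with $\rho^{(2)}(\widetilde M_0)\neq0$. Let $M_1$ be an $(n-3)$-manifold from Theorem~\ref{thm:main}, and put $M:=M_0\times M_1$. By the product formula for $L^2$-torsion, $M$ is $\det$-$L^2$-acyclic and $\rho^{(2)}(\widetilde M)=\chi(M_1)\cdot\rho^{(2)}(\widetilde M_0)$; see~\cite[Chapter~3]{lueck} for these facts. The product inequality for simplicial volume~\cite{vbc} gives
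\[
\sv M\leq\binom n3\cdot\sv{M_0}\cdot\varepsilon\cdot|\chi(M_1)|.
\]
The claim follows by taking $\varepsilon$ small.
\end{proof}

\end{document}
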